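\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Aspherical Symplectic Fano Manifolds]{Symplectic Fano Structures on Products of Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic Fano manifold, almost-K\"ahler, scalar curvature, convex integration}
\subjclass[2020]{53D05, 53D35, 53C15, 53C21}

\begin{abstract}
For every sufficiently large even $n$ we find closed hyperbolic surfaces $S$ such that the product K\"ahler form on $S^n$ deforms, through symplectic forms, to a form $\omega$ with $c_1=[\omega]$. Thus a symplectic Fano manifold can be aspherical, can fail to carry any metric of positive scalar curvature, and can have arbitrarily large index in a fixed dimension.

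More generally, we prove that on a product of sufficiently many hyperbolic surfaces every split cohomology class of positive volume is, after a finite covering, the class of a symplectic deformation of the product form.
\end{abstract}

\maketitle

\section{Introduction}
In K\"ahler geometry, positivity of the first Chern class controls both curvature and topology. A Fano manifold of complex dimension $n$ has a metric of positive Ricci curvature by Yau's theorem. It is covered by rational curves \cite{Mo}, and its {\it index}, the largest integer dividing $c_1$, is at most $n+1$ \cite{KO}.

A closed symplectic manifold $(M,\omega)$ is called {\it symplectic Fano}, or positive monotone, if $c_1(\omega)=[\omega]$ in $H^2(M;\R)$. In dimension four these are the del Pezzo surfaces \cite{OO}. Fine and Panov \cite{FP}, using a construction of Reznikov \cite{Re}, found non-K\"ahler examples starting in dimension 12. Those are twistor bundles with homogeneous Fano fibres, so they are still covered by pseudoholomorphic spheres and still admit positive scalar curvature. Li and Ruan \cite{LR} asked whether every symplectic Fano manifold is uniruled, and bounds for the index are asked for in \cite{CPS}. Recently Wu \cite{Wu} constructed aspherical symplectic manifolds with $c_1\cdot[\omega]^{n-1}>0$. They have $c_1^2=0$, so they are not Fano.

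The relation with scalar curvature was formulated by Kim and Sung \cite{KS}. For a deformation class $[[\omega]]$ of symplectic forms on $M^{2n}$ they put
$$Z(M,[[\omega]])=\sup_g\ (\mathrm{Vol}_g)^{-\frac{n-1}{n}}\int_M s_g\,d\mathrm{vol}_g,$$
where $g$ runs over the almost-K\"ahler metrics compatible with forms in $[[\omega]]$. They asked whether the sign of $Z$ governs a Kazdan--Warner trichotomy. In particular, $Z>0$ would force the existence of an almost-K\"ahler metric of positive scalar curvature.

We show that these properties fail even for symplectic Fano manifolds. In fact, symplectic deformation does not separate Fano manifolds from K\"ahler--Einstein manifolds of negative scalar curvature.

\begin{thm}\label{fano}
There is an integer $n_0$ such that, for every even $n\ge n_0$, there are closed hyperbolic surfaces $S$ of arbitrarily large genus with the following property. The product K\"ahler--Einstein form on $M=S^n$ is joined by a path of symplectic forms to a form $\omega$ with $c_1(\omega)=[\omega]$. Moreover:

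{\rm (a)} $M$ is aspherical, so there is no nonconstant $J$-holomorphic sphere for any $\omega$-tame $J$.

{\rm (b)} The index of $(M,\omega)$ is $|\chi(S)|$.

{\rm (c)} $Z(M,[[\omega]])=\infty$, but the scalar curvature of every Riemannian metric on $M$ is negative somewhere.
\end{thm}

This comes from a more general statement. If $\rho$ is an area form on $S$, we write $\rho_i$ for its pull-back from the $i$-th factor of $S^n$.

\begin{thm}\label{main}
There is an integer $n_0$ with the following property. Let $n\ge n_0$ and let $d_1,\dots,d_n$ be real numbers with $d_1\cdots d_n>0$. Then, for some closed surface $S$ of genus at least two, the class $\sum d_i[\rho_i]$ on $S^n$ contains a symplectic form which is joined to $\sum\rho_i$ by a path of symplectic forms.
\end{thm}

The condition $d_1\cdots d_n>0$ is necessary, since it says that the volume is positive. For $n=2$ both theorems are false, by Taubes' constraint $c_1\cdot[\omega]\le0$ when $b^+>1$ \cite{Ta}.

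The proof is a cohomological version of Gromov's convex integration \cite{Gr}, in which finite coverings supply the room for oscillation. If the classes of a loop of symplectic forms vary only by cup products with a fixed $\beta\in H^1$, then their mean is a symplectic class on a cyclic covering. In large genus we place many symplectic forms in one such family, by coding their classes as noncommutative polynomials. The question then becomes one about the convex hull of the volumes of the subproducts of $S^n$. Two constructions of symplectic fibrations show that this hull is as large as possible.

Section 2 contains two lemmas on coverings, and Section 3 constructs the fibrations. The convex integration is carried out in Section 4 and the coding in Section 5. Both theorems are proved in Section 6.

\section{Averaging on finite coverings}
Surfaces are closed, connected and oriented. Coverings are finite and preserve orientation. A form or class keeps its name when it is pulled back to a covering, and cohomology is real unless otherwise stated. Families of forms are continuous in the $C^\infty$ topology, and parameter spaces are compact metric spaces.

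\begin{lem}\label{average}
Let $M$ be a closed manifold, $\beta\in H^1(M;\Q)$, and let $\omega_{q,s}$, $(q,s)\in Q\times\R/\Z$, be a family of symplectic forms. Put $\Omega_q=\int[\omega_{q,s}]\,ds$ and suppose that $[\omega_{q,s}]-\Omega_q\in H^1(M)\cup\beta$. Then some covering of $M$ carries a family of symplectic forms $\tilde\omega_q$ in the classes $\Omega_q$. We can make $\tilde\omega_q$, at each point, as close as we wish to one of the forms $\omega_{q,s}$, uniformly in $q$ and in the point.
\end{lem}

\begin{proof}
After a convolution we may assume that the family is smooth in $s$. Represent a nonzero multiple of $\beta$ by $d\varphi$, where $\varphi:M\to\R/\Z$. By Hodge theory,
$$\omega_{q,s}=\theta_q+\gamma_{q,s}\wedge d\varphi+d\lambda_{q,s},$$
where $\theta_q$ represents $\Omega_q$ and the $\gamma_{q,s}$ are closed 1-forms with mean zero in $s$. Then $\Gamma_{q,s}=\int_0^s\gamma_{q,t}\,dt$ is closed and periodic in $s$. Take a component of the covering $\{(p,u)\in M\times\R/\Z:\varphi(p)=ku\}$. On it $du=d\varphi/k$, and
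$$\tilde\omega_q:=\theta_q+d(\lambda_{q,u}-k\Gamma_{q,u})=\omega_{q,u}+\tfrac1k\,d\varphi\wedge(\partial_s\lambda)_{q,u}.$$
Now let $k$ be large.
\end{proof}

\begin{lem}\label{frames}
Let $\Sigma$ be a surface of genus at least two with an area form $\rho$, and let $\Gamma\subset Sp(H^1(\Sigma;\Q))$ be a finite set. There are a surface $S$ and coverings $\pi,\pi_h:S\to\Sigma$, $h\in\Gamma$, such that $\pi_h^*=\pi^*\circ h$ on $H^1$ and $\pi_h^*\rho=\pi^*\rho$.
\end{lem}

\begin{proof}
Taking components of fibre products, we see that the elements $h$ which admit a pair $(\pi,\pi_h)$ form a group, and that finitely many of them can share the same $\pi$.

Let $c$ be a nonseparating simple closed curve with Poincar\'e dual $\gamma$. Cut $\Sigma$ along $c$ and glue $k$ copies cyclically to get $\pi$. The $k$ lifts of $c$ are homologous, so each is dual to $\pi^*\gamma/k$. If $\tau$ is a Dehn twist along one of them, then
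$$(\pi\tau)^*v=\pi^*\bigl(v\pm\tfrac1k v(c)\gamma\bigr).$$
Every primitive integral class occurs as $\gamma$. So our group contains all rational transvections, and these generate $Sp(H^1(\Sigma;\Q))$. Finally, $\pi$ and $\pi_h$ have the same degree, and Moser's theorem adjusts $\pi_h$ by an isotopy so that $\pi_h^*\rho=\pi^*\rho$.
\end{proof}

\section{Fibred forms with negative area on the base}
Let $C$ be the genus two curve $y^2=x^6-1$, with an area form $\rho$ of total area one, and put $\sigma=[\rho]$. On every covering of $C$ we have $c_1=-2\sigma$. Let $\zeta$ and $\eta$ be the positive multiples of $dx/y$ and $x\,dx/y$ with
$$[\re\zeta\wedge\im\zeta]=[\re\eta\wedge\im\eta]=\sigma.$$
The zeros of $\eta$ are simple and are not zeros of $\zeta$. The real and imaginary parts of $\zeta$ and of $\eta$ span the two eigenspaces of $x\mapsto-x$ in $H^1(C)$, so these two planes are rational and orthogonal. On a product, a subscript indicates the factor from which a form is pulled back.

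Let $B$ be a surface, which we number as factor $0$, and let $F$ be a product of Riemann surfaces. We call a closed 2-form on $B\times F$ {\it fibred} if its top power is positive and it tames the complex structure on each fibre $\{b\}\times F$. By Thurston's argument \cite{Th}, any two fibred forms are joined by a path of fibred forms: add a large multiple of $\rho_0$, interpolate linearly, and subtract the multiple again. If the two classes lie on a line parallel to $\sigma_0$, the classes along this path stay on that line.

We shall build fibred forms over an abstract surface $B_k$ of genus $k^2+1$ and transfer them as follows. Fix a rational basis $e_1,e_2$ of the plane of $\zeta$ with $e_1\cup e_2=\sigma$, and write $[\zeta]=z_1e_1+z_2e_2$. Let $e_1',e_2'$ be the first pair of a standard symplectic basis of $H^1(B_k;\Z)$, and put $\zeta'=z_1e_1'+z_2e_2'$. The surface $B_k$ covers $C$ with degree $k^2$. By Witt's theorem, a rational symplectic map of $H^1(B_k)$ takes $e_1',e_2'$ to $e_1/k,e_2/k$. Hence Lemma \ref{frames} gives a surface $B$, covering both $B_k$ and $C$, on which
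\begin{equation}\label{transfer}
\zeta'=[\zeta]/k,\qquad e_1'\cup e_2'=\sigma/k^2 .
\end{equation}

The first construction combines the use of perfectness by Kotschick and Morita \cite{KM} with fibre products over a fixed base, which also appear in \cite{Wu}.

\begin{prop}\label{flat}
There are $c>0$ and a covering $B\to C$ such that, for all $m\ge1$ and $a>-mc$, the class
$$a\sigma_0+\sum_{j=1}^m\bigl(\sigma_j+\sqrt c\,\im[\zeta_0\wedge\zeta_j]\bigr)$$
on $B\times C^m$ contains a fibred form.
\end{prop}

\begin{proof}
On $B_k\times C$ we have $\im(\zeta'\cup[\zeta])=e_1'\cup v_1+e_2'\cup v_2$, where $v_1,v_2\in H^1(C)$ do not depend on $k$. The flux homomorphism $\mathrm{Symp}_0(C,\rho)\to H^1(C)$ is onto, and its kernel $\mathrm{Ham}(C,\rho)$ is a perfect group \cite{Ba}. Choose $\varphi_1,\varphi_2$ with fluxes $v_1,v_2$. For some $k$, the element $[\varphi_1,\varphi_2]^{-1}$ is a product of $k^2$ commutators in $\mathrm{Ham}(C,\rho)$. This relation defines a flat $C$-bundle over $B_k$ with area-preserving holonomy. On its total space $\rho$ extends to a closed 2-form $\nu$ with $\nu^2=0$.

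The group $\mathrm{Symp}_0(C,\rho)$ is contractible, by \cite{EE} and Moser's theorem. So we may identify the bundle with $B_k\times C$. The integral of $\nu$ over the product of a loop in $B_k$ and a loop in $C$ is the flux of the holonomy of the first loop through the second, up to a universal sign which we absorb into the choice of $\varphi_1,\varphi_2$. By (\ref{transfer}), on $B\times C$ we get
$$[\nu]=\sigma_1+k^{-1}\im[\zeta_0\wedge\zeta_1]-c\,\sigma_0$$
for some real $c$. Since $(\im[\zeta_0\wedge\zeta_1])^2=2\sigma_0\sigma_1$ and $\nu^2=0$, we have $c=k^{-2}$.

Let $\nu_1,\dots,\nu_m$ be the pull-backs of $\nu$ to $B\times C^m$. Then $(\sum\nu_j)^{m+1}=0$, so $\sum\nu_j+(a+mc)\rho_0$ is fibred.
\end{proof}

In the second construction the sum of the areas of all the factors is negative.

\begin{prop}\label{three}
There are $\epsilon,\lambda>0$ and a covering $B\to C$ such that the class
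$$\epsilon(\sigma_1+\sigma_2-3\sigma_0)+\im[\zeta_1\wedge\zeta_2+\lambda\,\zeta_0\wedge(\eta_1+\eta_2)]$$
on $B\times C^2$ contains a fibred form.
\end{prop}

\begin{proof}
On $C^2$ put $\xi=\im(\zeta_1\wedge\zeta_2)$, $\phi=\eta_1+\eta_2$ and $\kappa_0=\rho_1+\rho_2$. The form $\phi$ has four zeros. Around them fix small disjoint balls with centred holomorphic coordinates $p=(x_1+iy_1,x_2+iy_2)$ in which $\xi=dx_1\wedge dy_2+dy_1\wedge dx_2$. On these balls $|\phi|$ is comparable to $|p|$. Let $\Lambda$ be a large number. Constants below are independent of $\Lambda$ unless we say otherwise.

We first modify the K\"ahler form. Put $q=|p|^2+e^{-2\Lambda}$ and $u=\Lambda(q^{1/\Lambda}-1)$. Since $i\partial q\wedge\bar\partial q\le q\,i\partial\bar\partial|p|^2$, we have
$$i\partial\bar\partial u\ \ge\ \Lambda^{-1}q^{1/\Lambda-1}\,i\partial\bar\partial|p|^2\ \ge\ \frac{e^{-2}}{\Lambda q}\,i\partial\bar\partial|p|^2 .$$
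Away from $p=0$, the function $u$ converges smoothly to $\log|p|^2$ as $\Lambda\to\infty$. Cut $u$ off near the boundary of each ball, and add a small fixed multiple of its $i\partial\bar\partial$ to $\kappa_0$. We obtain a K\"ahler form $\kappa\ge\kappa_0/2$, cohomologous to $\kappa_0$, such that $i\phi\wedge\bar\phi\wedge\kappa\ge\mathrm{const}\cdot\Lambda^{-1}\kappa_0^2$ outside the sets $\{|p|\le e^{-\Lambda}\}$. So we can choose $\lambda=O(\sqrt\Lambda)$ with
\begin{equation}\label{reserve}
\lambda^2\,i\phi\wedge\bar\phi\wedge\kappa\ \ge\ 5(\xi^2+\kappa_0^2)\qquad\text{outside }\{|p|\le e^{-\Lambda}\}.
\end{equation}

Next fix a smooth $\chi:\R\to[0,4]$ which is $0$ on $(-\infty,\frac12]$ and $4$ on $[1,\infty)$. In each ball put
$$F_2=x_1\,\chi(-\Lambda^{-1}\log|p|),\qquad h=\partial F_2/\partial x_1,$$
and let $F_1$ be a function supported in the balls and equal to $y_2$ near the support of $F_2$. For large $\Lambda$,
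\begin{equation}\label{cut}
\begin{gathered}
2\,dF_1\wedge dF_2\wedge\xi=-h\,\xi^2,\qquad |p|\,|dh|=O(1/\Lambda),\\
h\ge-1,\qquad h=4\ \text{ on }\{|p|\le e^{-\Lambda}\}.
\end{gathered}
\end{equation}

We work over the genus two surface $B_1$. Represent $\zeta'$ by a closed form supported in the first handle such that $\varrho=\re\zeta'\wedge\im\zeta'\ge0$; then $\int\varrho=1$. Choose closed 1-forms $\mu_1,\mu_2$ supported in the second handle with $\int\mu_1\wedge\mu_2=1$. Choose also a 1-form $\vartheta$ with $d\vartheta=\varrho-\mu_1\wedge\mu_2$, and an area form $\rho'$ of total area one. With $\omega_F=\xi+\epsilon\kappa$ and $E=\im(\zeta'\wedge\phi)$, define
$$\omega=\omega_F+\lambda E+\sqrt\epsilon\,(\mu_1\wedge dF_1+\mu_2\wedge dF_2)+\epsilon\,d(h\vartheta)+\epsilon(\rho'-4\varrho).$$
This form is closed and tames the complex structure on the fibres. By (\ref{transfer}) with $k=1$, it pulls back to the required class.

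We have $E^2=\varrho\wedge i\phi\wedge\bar\phi$, $\ \xi\wedge\phi\wedge\bar\phi=0$ and $E\wedge\mu_j=0$. With (\ref{cut}), this gives
\begin{align*}
\frac{\omega^3}{3\epsilon}={}&\varrho\wedge\bigl(\lambda^2\,i\phi\wedge\bar\phi\wedge\kappa+(h-4)\,\omega_F^2\bigr)+\rho'\wedge\omega_F^2\\
&+2\lambda\,E\wedge dh\wedge\vartheta\wedge\xi+O_\Lambda(\sqrt\epsilon),
\end{align*}
where the second line vanishes outside the balls, and the last constant may depend on $\Lambda$. Here $\omega_F^2=\xi^2+\epsilon^2\kappa^2>0$. For small $\epsilon$ the first term is nonnegative, by (\ref{reserve}) and (\ref{cut}). The second term is positive, and on the balls it is at least the fixed volume form $\rho'\wedge\xi^2$. The third is $O(\lambda|p||dh|)=O(\Lambda^{-1/2})$. So $\omega^3>0$ if we take first $\Lambda$ large and then $\epsilon$ small.
\end{proof}

From now on $c,\epsilon,\lambda$ are fixed. Choose an integer $m_0>1/c$, put $n_0=m_0+2$, and let $n\ge n_0$. We use $0$ as another name for the index $n$.

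Let $R=\R[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$, with basis $x^J=\prod_{j\in J}x_j$. The {\it top coefficient} of an element of $R$ is that of $x_1\cdots x_n$. For $\tau>0$, $1\le m<n$ and $a>-mc$, put
\begin{align*}
E_{\rm I}&=\prod_{j=1}^m(1+\tau x_j)\cdot\Bigl(1+\tau ax_0+\tau^2c\,x_0\sum_{j=1}^mx_j\Bigr),\\
E_{\rm II}&=(1+\tau\epsilon x_1)(1+\tau\epsilon x_2)(1+\tau^2x_1x_2)\bigl(1-3\tau\epsilon x_0+\tau^2\lambda^2x_0(x_1+x_2)\bigr).
\end{align*}
Their coefficients are the volumes of the subproducts for $\tau$ times the two classes above. Let $\mathcal E\subset R$ consist of the elements $E\prod(1+a_ix_i)$ and their images under permutations of the variables. Here $E$ is $1$, $E_{\rm I}$ or $E_{\rm II}$, the product is over the variables not occurring in $E$, and $a_i>0$.

\begin{lem}\label{cone}
The closed convex cone generated by $\mathcal E$ contains every element of $R$ whose constant term and top coefficient are nonnegative.
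\end{lem}

\begin{proof}
Letting each $a_i$ tend to $0$ or $\infty$, we see that the cone contains $Ex^J$ whenever $x^J$ involves no variable of $E$. In particular it contains every $x^J$. It remains to find $-x^J$ for $0<|J|<n$.

Let $m_0\le m<n$ and $I=\{0,\dots,m\}$. In the limit $a=-mc$, the term of degree $m+1$ in $E_{\rm I}$ vanishes. Letting $\tau\to\infty$ we get $x^{I\setminus\{0\}}-c\sum_{j\ge1}x^{I\setminus\{j\}}$ in the cone. Averaging over the permutations of $I$ gives a positive multiple of $(1-mc)\sum_{j\in I}x^{I\setminus\{j\}}$. As $mc>1$, the cone contains $-x^J$ for $|J|=m$.

Now let $1\le s<m_0$, and suppose that all monomials of degrees $s+1$ and $s+2$ lie in the cone with both signs. This holds for $s=m_0-1$ because $n\ge m_0+2$. Take $J$ disjoint from $\{0,1,2\}$ with $|J|=s-1$. We may discard the terms of degree greater than $s$ in $E_{\rm II}x^J$. Letting $\tau\to\infty$ gives $(x_1+x_2-3x_0)x^J$, and averaging gives $-(x_0+x_1+x_2)x^J$. This settles degree $s$, and the lemma follows by descending induction.
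\end{proof}

\section{Convex integration adapted to products of surfaces}
Let $\Sigma\to C$ be a covering and $V=H^1(\Sigma)$. Fix a linear map $r$ which assigns to each class in $V$ a closed 1-form representing it. Every class in $H^2(\Sigma^n)$ is uniquely of the form $\Omega=\sum a_i\sigma_i+\sum_{i<j}B_{ij}$ with $B_{ij}\in V\otimes V$. We call the $a_i$ its {\it areas}, and
$$\omega(\Omega)=\sum a_i\rho_i+\sum_{i<j}(r\otimes r)B_{ij}$$
its {\it standard form}. The group $G=Sp(V)^n$ acts on the cohomology ring of $\Sigma^n$ and fixes each $\sigma_i$. We call its elements {\it frames}. Rational frames are dense in $G$.

For a 2-form $\omega$ on a product of surfaces and $I\subset\{1,\dots,n\}$, let $P_I$ be the function obtained by restricting $\omega^{|I|}/|I|!$ to the tangent spaces of the factors in $I$ and dividing by $\prod_{i\in I}\rho_i$. Thus $P_\emptyset=1$. We call $\omega$ {\it totally positive} if all $P_I$ are positive. Adding $\sum t_i\rho_i$ to $\omega$ replaces $P_I$ by
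\begin{equation}\label{add}
\sum_{J\subset I}t^JP_{I\setminus J}.
\end{equation}
Hence the segment from a closed totally positive form to $\sum\rho_i$ consists of symplectic forms. Let $\mathcal P$ be the open set of classes whose standard forms are totally positive.

\begin{defn}
A {\it state} is a pair $(g,\omega)$ of a frame and a symplectic form on $\Sigma^n$. Its {\it class} is $g[\omega]$. It is {\it free} if $\omega$ is the standard form of a class in $\mathcal P$. A path of states $(g_s,\omega_s)$, $0\le s\le2$, is {\it admissible} if it is free for $s\le1$ and $g_s$ is constant for $s\ge1$.
\end{defn}

Lemma \ref{frames} turns a single state with rational frame into a symplectic form on a covering. For free states, the frame may even vary continuously.

\begin{lem}\label{mix}
Let $(g_y,\omega_y)$ be a family of states over a union $Y=Y_0\cup Y_1$ of compact sets. Suppose that the states are free on $Y_0$, and that on $Y_1$ the frame takes only finitely many values, all rational. Then for some covering $S\to\Sigma$ there is a family of symplectic forms $\tilde\omega_y$ on $S^n$ in the classes $g_y[\omega_y]$, with $\tilde\omega_y$ totally positive whenever $\omega_y$ is.
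\end{lem}

\begin{proof}
Write $g_y=(g_{y,1},\dots,g_{y,n})$ and $\Omega_y=g_y[\omega_y]$. On the compact set of all $g_{y,i}$ choose a finite partition of unity $\{\mu_h\}_{h\in\Gamma}$, indexed by rational elements of $Sp(V)$, with $\mu_h$ supported in a small ball about $h$. We require that each $h=g_{y,i}$ with $y\in Y_1$ belongs to $\Gamma$ and satisfies $\mu_h(h)=1$. If the balls are small enough, there is $\gamma>0$ such that all $P_I\ge\gamma$ for the forms
\begin{equation}\label{near}
\omega\bigl((h_1,\dots,h_n)^{-1}\Omega_y\bigr),\qquad y\in Y_0,\quad \mu_{h_i}(g_{y,i})>0\ \text{ for all }i.
\end{equation}
Take $\pi,\pi_h:S'\to\Sigma$ from Lemma \ref{frames}, and write
$$\pi_h^*r(h^{-1}v)=\pi^*r(v)+dF_h(v)$$
with $F_h$ linear in $v$. Let $S\to S'$ be a connected cyclic $k$-fold covering with a map $u:S\to\R/\Z$, $|du|=O(1/k)$, as in Lemma \ref{average}. We regard $S$ as a covering of $\Sigma$ through $\pi$.

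Let $y\in Y_0$. For each $i$, cut $\R/\Z$ into consecutive arcs of lengths $\mu_h(g_{y,i})$, in a fixed order. Let $\psi_{h,i}$ be the convolution of the indicator function of the $h$-th arc with a mollifier supported in $(-\delta,\delta)$. On the $i$-th factor of $S^n$ put
$$r_i(v)=r(v)+d\Bigl(\sum_h\psi_{h,i}(u)F_h(v)\Bigr),\qquad e_i=1-\sum_h\psi_{h,i}(u)^2 .$$
Then $0\le e_i\le1$, and the mean $\bar e_i$ of $e_i$ with respect to $\rho$ is $O(\delta+1/k)$. If $\Omega_y=\sum a_i\sigma_i+\sum B_{ij}$, define
$$\tilde\omega_y=\sum(a_i+Ae_i-A\bar e_i)\rho_i+\sum_{i<j}(r_i\otimes r_j)B_{ij},$$
where $A$ is a constant. This form is closed and has class $\Omega_y$.

Omit for a moment the terms containing $du$ or $\bar e_i$, and take $A=0$. At each point, what remains is a polynomial in the numbers $\psi_{h,i}(u)$, with coefficients bounded independently of $\delta$ and $k$. For each $i$, replace the largest of these numbers by $1$ and the others by $0$. This changes each of them by at most $e_i$, and produces the pull-back of a form (\ref{near}) by $\prod\pi_{h_i}$. So $P_I\ge\gamma-\gamma'\sum_{i\in I}e_i$, with $\gamma'$ independent of $\delta$ and $k$. Now restore $A$ and put $t_i=Ae_i$. By (\ref{add}),
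$$P_I\ \ge\ \sum_{J\subset I}t^J\Bigl(\gamma-\frac{\gamma'}A\sum_{i\in I\setminus J}t_i\Bigr)\ \ge\ \Bigl(\gamma-\frac{n\gamma'}A\Bigr)\sum_{J\subset I}t^J\ \ge\ \frac\gamma2$$
for $A=2n\gamma'/\gamma$. The omitted terms are as small as we wish if $\delta$ is small and then $k$ is large. Thus $\tilde\omega_y$ is totally positive.

For $y\in Y_1$, let $\tilde\omega_y$ be the pull-back of $\omega_y$ by $\prod\pi_{g_{y,i}}$. The two definitions agree on $Y_0\cap Y_1$.
\end{proof}

\begin{prop}\label{ci}
Let $\beta\in H^1(\Sigma^n;\Q)$ and $\mathcal D=H^1(\Sigma^n)\cup\beta$. Let $\Theta_q$ be a family of classes and $b_q$ a family of free states, $q\in Q$. Suppose that each $\Theta_q$ is a convex combination of the final classes of admissible paths which start at $b_q$ and whose classes stay in $\Theta_q+\mathcal D$. Suppose also that $b_q$ has class $\Theta_q$ for $q$ in a closed set $Q_0$.

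Then for some covering $S\to\Sigma$ there is a family of symplectic forms on $S^n$ in the classes $\Theta_q$, totally positive for $q\in Q_0$.
\end{prop}

\begin{proof}
Fix $q$ and finitely many paths as in the hypothesis. If $q\in Q_0$, take the constant path alone. For $q'$ near $q$ we perturb each path as follows. To its class at time $s$ add
$$(1-\tfrac s2)\bigl(\text{class of }b_{q'}-\text{class of }b_q\bigr)+\tfrac s2(\Theta_{q'}-\Theta_q).$$
Change its frames slightly, continuously in $q'$, so that they start at the frame of $b_{q'}$ and, for $s\ge1$, equal a rational frame independent of $q'$. Then add to its forms the small standard forms which produce the prescribed classes. The new paths satisfy the hypothesis at $q'$, with the same weights. If $q\notin Q_0$, we keep $q'$ outside $Q_0$. If $q\in Q_0$, we make the perturbation so small that all the forms are totally positive.

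A partition of unity now gives admissible paths $\gamma_j(q,\cdot)$, $j=1,\dots,N$, defined for $q$ in open sets $Q_j$. It also gives continuous weights $p_j\ge0$, supported in $Q_j$ and of sum one, for which the weighted mean of the final classes is $\Theta_q$. Choose $\chi_j:Q\to[0,1]$ supported in $Q_j$ and equal to $1$ on the support of $p_j$. The paths $\gamma_j(q,\chi_j(q)s)$ extend to all of $Q$ by the constant state $b_q$. Together they form a family of states over $Q\times T$, where $T$ is a star with $N$ legs. Lemma \ref{mix}, with $Y_0=\{\chi_js\le1\}$ and $Y_1=\{\chi_js\ge1\}$, turns it into a family of symplectic forms, totally positive over $Q_0$.

For each $q$ consider the loop in $T$ which runs out and back along each leg in turn. It travels for a total time $\delta$ and rests at the end of the $j$-th leg for time $(1-\delta)p_j(q)$. The corresponding loop of forms has mean class $\Theta_q+e_q$, with $e_q\in\mathcal D$ and $e_q=O(\delta)$. For small $\delta$ we may subtract $\omega(e_q)$ from the whole loop without losing nondegeneracy, or total positivity over $Q_0$. Now apply Lemma \ref{average}. It preserves total positivity, which is an open pointwise condition. Finally, every covering of $\Sigma^n$ is covered by some $S^n$.
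\end{proof}

\section{Symplectic classes from noncommutative polynomials}
Put $L=4n+4$. By a {\it word} we mean a word of length between $1$ and $L$ in the letters $X_1,\dots,X_n,Y_1,\dots,Y_n$. Its {\it type} is the subscript of its last letter. The letters $Y_i$ play no role until Section 6.

Choose a covering $\Sigma\to C$ which factors through the surfaces $B$ of Propositions \ref{flat} and \ref{three}. Take its genus so large that it contains disjoint one-holed subsurfaces of genus five, one for each word. In each of them, the compactly supported classes orthogonal to $H^1(C)$ form a rational space of dimension at least six, which is not isotropic. So to each word $u$ we can assign rational classes $\alpha_u,\beta_u$, supported in its subsurface and orthogonal to $H^1(C)$, with $\alpha_u\cup\beta_u=\sigma$. We choose $r$ so that it respects these supports and gives the harmonic representatives on $H^1(C)$. If $u$ has type $i$, we place $\alpha_u,\beta_u$ on the $i$-th factor of $\Sigma^n$.

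Let $W_i$ be the Euclidean space whose orthonormal basis consists of the words of type $i$ and two more vectors, named $\zeta_i$ and $\eta_i$. For these two, $\alpha$ and $\beta$ denote the real and imaginary parts of the classes of the same name. For an endomorphism $Mv=\sum_uM_{uv}u$ of $W=\bigoplus W_i$, put
$$[M]=\sum_{u,v}M_{uv}\,\alpha_u\cup\beta_v\in H^2(\Sigma^n).$$
The block $W_i\to W_i$ contributes only its trace times $\sigma_i$. The group $\prod GL(W_i)$ embeds in $G$, acting on the $\alpha$'s and dually on the $\beta$'s, and $g[M]=[gMg^{-1}]$. The {\it graph} of $M$ has an edge $v\to u$ when $M_{uv}\ne0$. By a cycle we mean a simple directed cycle, and a loop is a cycle of length one.

Fix any $d\in\R^n$ and put $D=\sum d_i\sigma_i$.

\begin{lem}\label{pos}
A class with positive areas lies in $\mathcal P$ in each of the following cases.

{\rm (a)} It is $D+[M]$, where $M$ involves only words, and each cycle of $M$ other than a loop passes through two words of the same type.

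{\rm (b)} It is $\sum a_i\sigma_i+\im[\Phi]$, where $\Phi$ is a holomorphic 2-form pulled back from $C^n$.
\end{lem}

\begin{proof}
(a) At a given point, the forms of at most one word on each factor are nonzero. So $P_I$ is $\prod_{i\in I}a_i$ plus multiples of principal minors of $M$, taken on words of distinct types and with the diagonal set to zero. A nonzero term of such a minor would give an excluded cycle. Hence $P_I=\prod_{i\in I}a_i$.

(b) The standard form tames the product complex structure, and all subproducts are complex.
\end{proof}

Let $\mathcal A=\R\langle X_1,\dots,X_n\rangle$ be the free associative algebra. For $f\in\mathcal A$ with constant term $1$ and degree at most $L$, define the companion operator $M_f$ by
$$M_f(X_i)=f-1,\qquad M_f(uX_i)=-u\quad\text{for words }u,$$
and let it vanish on all other basis vectors. Extending $u\mapsto\alpha_u$ linearly, we have
\begin{equation}\label{slice}
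[M_f]=[M_1]+\alpha_{f-1}\cup\beta,\qquad\text{where }\beta=\sum_i\beta_{X_i}.
\end{equation}
So $f\mapsto D+[M_f]$ is an affine map into one coset of $\mathcal D=H^1(\Sigma^n)\cup\beta$. As for ordinary companion matrices, a factorization of $f$ makes $M_f$ block triangular.

\begin{lem}\label{factor}
Let $m_1,\dots,m_k$ be words of the form $X_i$ or $X_iX_j$ with $i\ne j$, of total length $e<L$. Let
$$f=(1+t_1m_1)\cdots(1+t_km_k)\,h,$$
where $h$ has constant term $1$ and degree at most $L-e$. There is $U\in\prod GL(W_i)$, continuous in $t$ and independent of $h$, such that the cycles of $U^{-1}M_fU$ are those of $M_h$, with the same entries, together with one cycle for each $l$, disjoint from all the others:
\begin{itemize}
\item if $m_l=X_i$, a loop with entry $t_l$ at a word of type $i$;
\item if $m_l=X_iX_j$, a cycle with entries $-1,t_l$ through two words of types $i,j$.
\end{itemize}
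Here the graph is the union of the graphs for all $t$. Appending factors with $t_l=0$ does not change $U$.
\end{lem}

\begin{proof}
The basis vectors other than words in the $X_i$ span an invariant summand without cycles, on which we take $U=1$. First let $f=(1+tm)h$, with $m$ of length $e$. Call a word in the $X_i$ short if its length is at most $L-e$, and long otherwise. Put $Uw=(1+tm)w$ for short $w$ and $Uw=w$ for long $w$. This map is unipotent and preserves types.

If $u(0)$ denotes the constant term, then $M_f(uX_i)=u(0)f-u$ for every $u\in\mathcal A$ of degree less than $L$. So for short $w=uX_i$,
$$M_fUw=(1+tm)(u(0)h-u)=UM_hw.$$
Thus $U^{-1}M_fU$ preserves the span of the short words and equals $M_h$ there. For long $w=uX_i$ we find
$$U^{-1}M_fUw=\begin{cases}-u&\text{if $u$ is long,}\\ -u+t\,mu&\text{if $u$ is short.}\end{cases}$$
So exactly one edge leads from each long word to a long word. Following these edges repeatedly puts $m$ in front and deletes letters at the end. Therefore the only cycle among long words consists of the long prefixes of $mmm\cdots$, and it is as described. For several factors, repeat the argument on the span of the short words, with $L-e$ in place of $L$.
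\end{proof}

For $\mathbf a=(a_1,\dots,a_n)$ with all $a_i>0$, put
$$\ell_{\mathbf a}=(1+(a_1-d_1)X_1)\cdots(1+(a_n-d_n)X_n).$$
The class $D+[M_{\ell_{\mathbf a}}]$ has areas $a_i$. Let $\ell=\ell_{(1,\dots,1)}$, and let $U_*$ be given by Lemma \ref{factor} for this product. By Lemma \ref{pos}(a),
$$b(d)=\bigl(U_*,\ \omega(D+[U_*^{-1}M_\ell U_*])\bigr)$$
is a free state. It has class $D+[M_\ell]$ and is continuous in $d$. We call $f$ {\it reachable} if $D+[M_f]$ is the final class of an admissible path which starts at $b(d)$ and whose classes stay in $D+[M_1]+\mathcal D$.

Let $\mathcal I\subset\mathcal A$ be the ideal spanned by the monomials in which some letter is repeated. For $f\in\mathcal A$ put
$$\hat f=f(x_1,\dots,x_n)\prod(1+d_ix_i)\in R.$$

\begin{lem}\label{reach}
The following polynomials are reachable.

{\rm (i)} Any product $f$ of $\ell_{\mathbf a}$ with at most $2n+4$ further factors $1+tX_i$ on the right, provided that $D+[M_f]$ has positive areas.

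{\rm (ii)} Any $\ell_{\mathbf a}(1+z)$ with $z\in\mathcal I$ of degree at most $3n+4$.

{\rm (iii)} For each $v\in\mathcal E$, some $f$ of degree at most $n+4$ with $\hat f=v$.
\end{lem}

\begin{proof}
For (i) and (ii), start at $\ell$ and move the coefficients of the factors linearly to their final values, using the frames $U$ of Lemma \ref{factor}. The areas vary linearly, so they stay positive. The linear factors give only loops. A cycle of $M_{1+z}$ contains a word occurring in $z$ and all its prefixes, and two of these have the same type. So all these states are free by Lemma \ref{pos}(a). We let the path be constant for $s\ge1$.

In (iii), the case $E=1$ is covered by (i). In the other cases, up to a renaming of the indices which does not affect the argument, we can take
$$f=\ell_{\mathbf a}\,(1+bX_1X_2)\Bigl(1+tX_0+b'\sum_{j=1}^mX_0X_j\Bigr),\qquad a_0=1.$$
For $E_{\rm I}$ we omit the middle factor and put $b=0$, $a_1=\dots=a_m=\tau$, $b'=\tau^2c$, $1+t=\tau a$ and $\theta=\zeta$. For $E_{\rm II}$ we put $m=2$, $a_1=a_2=\tau\epsilon$, $b=\tau^2$, $b'=\tau^2\lambda^2$, $1+t=-3\tau\epsilon$ and $\theta=\eta$.

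Now let $\mathbf a,b,b',t$ vary in a compact set with $b,b'\ge0$. By Lemma \ref{factor}, the graph of $U^{-1}M_fU$ has at most two strongly connected components with more than one vertex. One is the star joining $X_0$ to the words $X_0X_j$ by pairs of entries $-1,b'$. The other is the cycle with entries $-1,b$.

Given $\delta>0$, we conjugate by a positive diagonal matrix $\Delta$, depending continuously on $(b,b')$ alone, with two effects. First, it changes the pair $-1,b$ to
$$-\sqrt{b+\delta^2},\qquad b/\sqrt{b+\delta^2},$$
and likewise for $b'$. Second, it makes all entries between different components smaller than $\delta$. The latter is achieved by rescaling whole components, since the components form an acyclic graph.

Next choose a signed permutation $O\in\prod SO(W_i)$ which takes $\zeta_0$ to $X_0$ and $\theta_j$ to $\pm X_0X_j$. In the case of $E_{\rm II}$ it should also take $\zeta_1,\zeta_2$, up to sign, to the vertices of the other cycle. Note that
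$$\alpha_u\cup\beta_v-\alpha_v\cup\beta_u=\im\bigl((\alpha_u+i\beta_u)\cup(\alpha_v+i\beta_v)\bigr).$$
So, with suitable signs, the frame $g=U\Delta O$ satisfies
\begin{equation}\label{normal}
\begin{split}
g^{-1}(D+[M_f])={}&\sum a_i\sigma_i+t\sigma_0\\
&+\im\Bigl[\sqrt b\,\zeta_1\wedge\zeta_2+\sqrt{b'}\,\zeta_0\wedge\sum_{j=1}^m\theta_j\Bigr]+\text{error},
\end{split}
\end{equation}
where the error is bounded by a constant times $\delta$. This frame does not depend on $t$.

The path has four stages. In the first, we keep $f=\ell$ and move the frame from $U_*$ to $U_*\Delta$ by positive diagonal matrices. These states are free by Lemma \ref{pos}(a). In the second, we move the frame on to $U_*\Delta O$ by a path in $\prod SO(W_i)$. In these frames the class is $\sum\sigma_i$ up to an error of order $\delta$. In the third, we keep $t=0$ and move $\mathbf a,b,b'$ to their final values, using the frame $g$. For small $\delta$, the states of the second and third stages are free, by (\ref{normal}), Lemma \ref{pos}(b) and the openness of $\mathcal P$.

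In the fourth stage the frame is fixed and only $t$ varies. Ignore the error at first. The standard form at $t=0$ tames the product complex structure, so it is fibred over factor $0$. At the final value of $t$, the class (\ref{normal}) also contains a fibred form. It is $\tau$ times the form of Proposition \ref{flat} or \ref{three}, plus $\sum a_i\rho_i$ over the remaining factors. Join the two by the path of fibred forms described in Section 3. Its classes are those of (\ref{normal}) without the error, with $t$ in a bounded interval. This path does not depend on $\delta$. So for small $\delta$ it remains symplectic when we add the standard forms of the errors.
\end{proof}

\begin{prop}\label{hull}
Let $f=1+\sum y_iX_i$, and suppose that $\hat f$ has positive top coefficient. Then $f$ is a convex combination of reachable polynomials.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of polynomials in Lemma \ref{reach}(i) and (iii). They have degree at most $3n+4$. Let $K$ be the closed convex cone which they generate in the finite-dimensional algebra $\mathcal A/\mathcal I$. Since $\ell_{\mathbf a}$ is affine in each $a_i$, there are real numbers $c_{\mathbf a}$ with
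\begin{equation}\label{one}
1=\sum_{\mathbf a\in\{1,2\}^n}c_{\mathbf a}\ell_{\mathbf a}.
\end{equation}
For $i\ne j$ and all $s\in\R$,
$$(1+sX_i)(1+X_j)(1-sX_i)(1-X_j)\equiv1+s[X_i,X_j]\pmod{\mathcal I}.$$
Let $p,p'$ each be a product of at most $n$ factors $1+tX_l$ with $t\ge0$. Letting $s\to\pm\infty$, we find $\pm\ell_{\mathbf a}\,p\,[X_i,X_j]\,p'\in K$. By (\ref{one}), these elements span the kernel of the surjection $\mathcal A/\mathcal I\to R$, $h\mapsto\hat h$. Hence $K$ is the inverse image of a closed cone containing $\mathcal E$.

By Lemma \ref{cone}, a polynomial $h$ with constant term $1$ lies in the interior of $K$ whenever $\hat h$ has positive top coefficient. In finite dimensions, a convex set contains the interior of its closure. So such an $h$ is congruent modulo $\mathcal I$ to a convex combination of elements of $\mathcal F$.

Put $f_1=2^{-n}\sum_{\mathbf a\in\{1,2\}^n}\ell_{\mathbf a}$, and apply this to $h=(f-\delta f_1)/(1-\delta)$ for a small $\delta>0$. We get
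$$f=(1-\delta)f_2+\delta(f_1+z),$$
where $f_2$ is in the convex hull of $\mathcal F$ and $z\in\mathcal I$ has degree at most $3n+4$. By (\ref{one}),
$$f_1+z=2^{-n}\sum_{\mathbf a\in\{1,2\}^n}\ell_{\mathbf a}(1+2^nc_{\mathbf a}z),$$
and each polynomial in this sum is reachable by Lemma \ref{reach}(ii).
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{fano}}
The classes $D+[M_f]$ contain the auxiliary term $[M_1]$. We remove it by rotating it and averaging again.

\begin{proof}[Proof of Theorem \ref{main}]
Choose a path $d(t)$, $0\le t\le1$, from $(1,\dots,1)$ to the given vector $(d_1,\dots,d_n)$, along which at most one coordinate vanishes at a time. The expression
\begin{equation}\label{vol}
\prod_id_i(t)+\sum_iy_i\prod_{j\ne i}d_j(t)
\end{equation}
is then a nonconstant affine function of $y$ for each $t$. So there is a continuous $y(t)$ with $y(0)=y(1)=0$ which makes it positive. Put $D_t=\sum d_i(t)\sigma_i$ and $f_t=1+\sum y_i(t)X_i$. For $d=d(t)$, the top coefficient of $\hat f_t$ is (\ref{vol}).

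Let $w=(w_u)$ range over the torus with one angle $w_u$ for each word $u$ of length less than $L$. Define
$$N_w(uX_i)=-\cos w_u\cdot u,\qquad N_w(uY_i)=-\sin w_u\cdot u,$$
and let $N_w$ vanish on the other basis vectors. Thus $N_0=M_1$. Define linear maps
$$A_iu=\cos w_u\cdot uX_i+\sin w_u\cdot uY_i,\qquad A_i'u=-\sin w_u\cdot uX_i+\cos w_u\cdot uY_i.$$
Let $T_w$ fix the one-letter words and the vectors $\zeta_i,\eta_i$, and put inductively
$$T_w(uX_i)=A_iT_wu,\qquad T_w(uY_i)=A_i'T_wu.$$
Then $T_w$ is orthogonal and preserves length and type. As a frame, it therefore fixes $\alpha_{X_i}$ and $\beta$ and preserves $\mathcal D$. Since $N_wA_i=-1$ and $N_wA_i'=0$, we have $T_wN_0T_w^{-1}=N_w$. By (\ref{slice}),
$$\Theta_{t,w}:=T_w(D_t+[M_{f_t}])=D_t+\alpha_{f_t-1}\cup\beta+[N_w].$$

Let $b_{t,w}$ be the state $b(d(t))$ with its frame multiplied on the left by $T_w$. Do the same to the admissible paths supplied by Proposition \ref{hull}. Since $f\mapsto[M_f]$ is affine, the first hypothesis of Proposition \ref{ci} holds. At $t=0$ we have $\ell=1=f_0$, so the second holds with $Q_0=\{t=0\}$. We obtain, on a covering, a family of symplectic forms in the classes $\Theta_{t,w}$, totally positive for $t=0$.

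Now
$$[N_w]=-\sum_u\alpha_u\cup\sum_i\bigl(\cos w_u\,\beta_{uX_i}+\sin w_u\,\beta_{uY_i}\bigr).$$
The angle $w_u$ occurs only in the $u$-th term, which has mean zero and is a cup product with the rational class $\alpha_u$. So we may apply Lemma \ref{average} to each angle in turn, keeping $t$ and the remaining angles as parameters. This removes $[N_w]$. On some covering $S^n$ we are left with a path of symplectic forms $\omega_t$ in the classes $D_t+\alpha_{f_t-1}\cup\beta$. The form $\omega_1$ has class $\sum d_i\sigma_i$. The form $\omega_0$ is totally positive, so it is joined to $\sum\rho_i$ by a segment of symplectic forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
For even $n\ge n_0$, take $d_1=\dots=d_n=-2$ above. The first Chern class is constant along a path of symplectic forms, so $c_1(\omega)=-2\sum\sigma_i=[\omega]$. Any two product area forms are joined by a segment of symplectic forms, and further coverings of $S$ give arbitrarily large genus. Statements (a) and (b) are clear.

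For (c), recall from \cite{GL} that if a closed manifold admits nonpositive sectional curvature, then every metric of nonnegative scalar curvature on it is flat. As $\chi(M)\ne0$, there is no such metric on $M$.

By Blair's formula \cite{Bl}, the total scalar curvature of a metric compatible with a symplectic form $\omega'$ is $4\pi c_1\cdot[\omega']^{n-1}/(n-1)!$ minus a constant multiple of the squared $L^2$ norm of its Nijenhuis tensor. Evans \cite{Ev} proved that the infimum of this norm is zero when $[\omega']$ is rational. Rational symplectic forms are dense, so it suffices to find forms in $[[\omega]]$ whose volumes tend to zero while $c_1\cdot[\omega']^{n-1}$ has a positive limit.

Pull back to $M$ the forms $\sum\nu_j+\delta\rho_0$ of Proposition \ref{flat}, with $m=n-1$ and $\delta\to0^+$. They are fibred, so they lie in $[[\omega]]$, and their volumes tend to zero. In the limit, $c_1\cdot[\omega']^m/m!$ becomes
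$$-2\Bigl(\sum_{i=0}^m\sigma_i\Bigr)[\nu_1]\cdots[\nu_m]=2(mc-1)\,\sigma_0\cdots\sigma_m>0.\qedhere$$
\end{proof}

\begin{remark}
We have not computed $n_0$. It depends only on the number of commutators needed in Proposition \ref{flat}, and the method does not reach dimension six. In Theorem \ref{fano} the parity of $n$ is forced, since $c_1^n<0$ on $S^n$ for odd $n$.
\end{remark}

\begin{remark}
The construction uses large coverings throughout. It leaves open whether a simply connected symplectic Fano manifold must admit positive scalar curvature, and whether its index is at most $n+1$.
\end{remark}

\end{document}
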